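\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\renewcommand{\P}{\mathbb P}
\newcommand{\p}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}

\begin{document}
\title[A rationally connected fourfold without positive K\"ahler models]{A rationally connected fourfold without K\"ahler models of nonnegative holomorphic sectional curvature}
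\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact K\"ahler manifold with positive holomorphic sectional curvature is rationally connected, and for surfaces the converse is true. We prove that in dimension four the converse fails even up to birational equivalence. We construct a rationally connected projective fourfold such that none of its smooth birational models has a K\"ahler metric with nonnegative holomorphic sectional curvature, or with nonnegative $k$-Ricci curvature for some $k$. The obstruction is an energy attached to a pencil. The curvature condition bounds this energy from above, and the bound is incompatible with many multiple fibres.
\end{abstract}
\maketitle
{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

A projective manifold is \emph{rationally connected} when a general pair of its points lies on a rational curve. Yau conjectured \cite[Problem~47]{Yau82} that a compact K\"ahler manifold with positive holomorphic sectional curvature is projective and rationally connected. This was proved by Heier and Wong \cite{HW20} for projective manifolds and by Yang \cite{Yang18} in general.

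Yang then asked which curvature conditions \emph{characterize} rational connectedness \cite{Yang20}. For Hermitian metrics there are now two answers. Li, Zhang and Zhang \cite{LZZ25} showed that a projective manifold is rationally connected exactly when its tangent bundle has positive mean curvature. Qing, Sun and Zhou \cite{QSZ26} showed that the tangent bundle is then uniformly RC-positive, which is the converse of the main theorem of \cite{Yang20}.

Yau's condition is more rigid. By Hitchin \cite{Hit75} and S.~Zhang \cite{Zha26}, a compact complex surface has a K\"ahler metric with positive holomorphic sectional curvature if and only if it is rational. In higher dimensions the place of this condition between rationality and rational connectedness is open; see \cite[Problem~67]{Yau93} and \cite[Section~1.3]{Zha26}. Sha and Wang \cite{SW26} found uniruled manifolds with no K\"ahler metric of nonnegative scalar curvature. An obstruction on one manifold, however, says nothing about the other manifolds birational to it. Since rational connectedness is a birational property, the natural converse to Yau's conjecture is the following.

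\medskip\noindent\textbf{Question.} Is every rationally connected projective manifold birational to a compact K\"ahler manifold with positive holomorphic sectional curvature?
\medskip

We show that the answer is negative in dimension four. The proof applies to a family of curvature conditions, introduced by Chu, Lee and Tam \cite{CLT22}.

\begin{definition}
A K\"ahler manifold $(Y,\omega)$ has \emph{nonnegative mixed curvature} if there is a constant $a\in[0,1]$ such that
\begin{equation}\label{mixed}
a\,\Ric(e,\bar e)+(1-a)\,R(e,\bar e,e,\bar e)\geq0
\end{equation}
for every unit vector $e\in T^{1,0}Y$.
\end{definition}

The main result of this paper is:

\begin{theorem}\label{main}
There is a smooth rationally connected projective fourfold $X$ such that no compact K\"ahler manifold bimeromorphic to $X$ has nonnegative mixed curvature.
\end{theorem}

The $k$-Ricci curvature $\Ric_k$ is the Ricci curvature of the restrictions of the curvature tensor to complex $k$-planes. Thus $\Ric_1$ is the holomorphic sectional curvature. Ni \cite{Ni21} proved that each of the conditions $\Ric_k>0$ implies rational connectedness. Averaging over the $k$-planes through $e$ shows that $\Ric_k\geq0$ implies \eqref{mixed} with $a=(k-1)/(\dim Y-1)$. Hence none of these conditions characterizes rational connectedness, even birationally.

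\begin{corollary}
No smooth birational model of the rationally connected fourfold $X$ has a K\"ahler metric with nonnegative holomorphic sectional curvature. More generally, none has a K\"ahler metric with $\Ric_k\geq0$ for some $1\leq k\leq4$.
\end{corollary}

The fourfold is an isotrivial Fano fibration over $\P^1$. We use the following fibres.

\begin{definition}\label{adm}
Let $F$ be a Fano variety of Picard number one with terminal quotient singularities. We call $F$ \emph{admissible} if
\begin{enumerate}
\item $(F,\frac1k\mathcal M)$ is canonical for every linear system $\mathcal M\sim_\Q-kK_F$, $k>0$, without fixed components;
\item the $\alpha$-invariant of $F$ is greater than $1$.
\end{enumerate}
\end{definition}

In the usual terminology, $F$ is birationally superrigid and exceptional. Let $\iota\neq\mathrm{id}$ be an involution of $F$. For even $N$, let $C_N$ be the smooth projective curve $s^2=t^N-1$, and put
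\[
X_N=(F\times C_N)\big/\big((y,s,t)\sim(\iota y,-s,t)\big).
\]
The map $t:X_N\to\P^1$ has general fibre $F$, and it has double fibres over the $N$-th roots of unity $t_1,\dots,t_N$. Since $F$ is rationally connected \cite{Zha06}, so is $X_N$ \cite{GHS03}.

\begin{theorem}\label{general}
Let $F$ be admissible. If $N$ is sufficiently large, then no compact K\"ahler manifold bimeromorphic to $X_N$ has nonnegative mixed curvature.
\end{theorem}

Theorem \ref{main} follows by taking for $F$ the threefold in $\P(2,3,4,5,6,7)$ given by
\begin{equation}\label{F}
\begin{aligned}
&x_2^6+x_3^4+x_4^3+x_6^2+x_5x_7=0,\\
&c_1x_2^7+c_2x_2x_6^2+c_3x_3^2x_4^2+c_4x_4x_5^2+c_5x_7^2=0.
\end{aligned}
\end{equation}
Here $x_j$ has degree $j$, the $c_i$ are general, and $\iota$ changes the sign of $x_6$.

We describe the proof of Theorem \ref{general}. Let $(Y,\omega)$ be a model with nonnegative mixed curvature, and let $u=\log|dt|^2_\omega$. A Bochner formula bounds the Dirichlet energy of truncations of $u$ by a multiple of the volume of a fibre. The total volume of $Y$ does not enter. The double fibres may be contracted on $Y$, so this bound is not by itself a numerical obstruction. However, the scalar curvature is nonnegative and $\alpha(F)>1$. Together these facts prevent the volume of $\omega$ from escaping towards a subvariety of $F$, and they force $u$ to tend to $-\infty$ at a definite rate near a double fibre. For large $N$ there is not enough energy for this to happen at every double fibre.

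Bochner formulas in the directions normal to a fibration were used for this curvature condition by Matsumura \cite{Mat22} and by Zhang and Zhang \cite{ZZ23}. Our use of the scalar curvature is a weighted integral form of Yau's Schwarz lemma for volume forms \cite{Yau78}. We also rely on Kiselman's minimum principle \cite{Kis78} and on the positivity theorem of Cao, Guenancia and P\u aun \cite{CGP21}. Okada \cite{Oka14} and Kim, Okada and Won \cite{KOW18} studied the birational rigidity and the $\alpha$-invariant of the general threefold of type $(12,14)$ in $\P(2,3,4,5,6,7)$. We treat the special member \eqref{F} by their method, which goes back to \cite{CPR00}.

\begin{remark}
We do not settle the Question in dimension three. Smooth del Pezzo surfaces have $\alpha\leq1$, so Theorem \ref{general} does not apply to threefolds. We also leave open Yau's question whether positive holomorphic sectional curvature implies unirationality.
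\end{remark}

Section \ref{pencil} contains two estimates that hold for every pencil. Section \ref{volume} derives the consequences of admissibility. We prove Theorem \ref{general} in Section \ref{proof} and Theorem \ref{main} in Section \ref{example}.

\section{Pencils on K\"ahler manifolds with nonnegative mixed curvature}\label{pencil}

We write $dd^c=\sqrt{-1}\p\bar\p$ and $\Delta=\mathrm{tr}_\omega dd^c$. Let $(Y,\omega)$ be a compact K\"ahler manifold of dimension $n=m+1$ satisfying \eqref{mixed}. Averaging over $e$ shows that its scalar curvature is nonnegative.

Let $t$ be a nonconstant meromorphic function on $Y$. Let $W\to Y$ be a smooth modification on which $t$ is a morphism to $\P^1$, with fibres $W_t$. Put
\[
v_0=\int_{W_t}\omega^m,\qquad dV=\frac{\omega^n}{nv_0},\qquad P_t=\frac{\omega^m|_{W_t}}{v_0},
\]
\[
d\ell=\sqrt{-1}\,dt\wedge d\bar t,\qquad u=\log|dt|^2_\omega.
\]
For general $t$, $P_t$ is a probability measure, and
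\begin{equation}\label{coarea}
e^u\,dV=P_t\wedge d\ell .
\end{equation}

By a \emph{conformal factor} we mean an $L^1_{\rm loc}$ weight $f$ of a singular metric $e^{-f}d\ell$ on $\P^1$. Its curvature $dd^cf$ is a current on all of $\P^1$, and $\|f\|$ denotes the total variation of this current. A change of coordinate on $\P^1$ adds the same harmonic function to $u$ and to $f$. So $u-f$ does not depend on the coordinate.

Where $t$ is a submersion, choose a unitary frame $e_1,\dots,e_n$ with $e_2,\dots,e_n$ tangent to the fibres. For real functions $v,v'$ put
\[
Q(v,v')=\mathrm{Re}\Big(v_1v'_{\bar1}+a\sum_{k>1}v_kv'_{\bar k}\Big).
\]
Let $\mathcal L$ be the operator defined by $\int v'\mathcal Lv\,dV=-\int Q(v,v')\,dV$ for compactly supported $v'$.

\begin{lemma}\label{bochner}
We have $\mathcal Lu\geq2(1-a)\sum_{k>1}|u_k|^2$. If $f$ is a smooth real function of $t$, then $\mathcal Lf=e^uf_{t\bar t}$.
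\end{lemma}

\begin{proof}
The horizontal lift $Z$ of $\p/\p t$ has components $Z^i=e^{-u}g^{i\bar j}\,\overline{t_j}$. The divergence of $e^uZ$ is $\Delta\bar t=0$. Therefore
\[
\mathcal L=a\Delta+(1-a)\,e^u\,\mathrm{Re}(Z\bar Z),
\]
which gives the second assertion.

In the frame above $t_k=0$ for $k>1$. Since $\omega$ is K\"ahler, the covariant Hessian $t_{ik}$ is symmetric. We have $u_k=t_{1k}/t_1$ and
\[
u_{i\bar j}=R_{i\bar j1\bar1}+|t_1|^{-2}\sum_{k>1}t_{ik}\overline{t_{jk}}.
\]
Thus $\Delta u\geq\Ric_{1\bar1}$ and $u_{1\bar1}=R_{1\bar11\bar1}+\sum_{k>1}|u_k|^2$. The $\bar k$-component of $\nabla_Z\bar Z$ is $e^{-2u}\overline{t_1}(t_{k1}-u_1t_k)$. This is $0$ for $k=1$ and $e^{-u}u_k$ for $k>1$. Hence
\[
e^uZ\bar Zu=R_{1\bar11\bar1}+2\sum_{k>1}|u_k|^2,
\]
and \eqref{mixed} completes the proof.
\end{proof}

The indeterminacy locus of $t$ has real codimension at least four. So there are smooth functions $0\leq\chi_j\leq1$ vanishing near it, with $\chi_j\to1$ almost everywhere and $\|d\chi_j\|_{L^3}\to0$. Write locally $t=s_1/s_0$. For a smooth conformal factor $f$,
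\begin{equation}\label{dsh}
u-f=\log|s_0ds_1-s_1ds_0|^2-2\log(|s_0|^2+|s_1|^2)+f_0(t),
\end{equation}
where $f_0$ is smooth on $\P^1$. Both logarithms are quasi-plurisubharmonic. By \eqref{coarea}, the pull-back of a smooth function on $\P^1$ has gradient in $L^2(Y)$. Hence $u-f\in L^q(Y)$ for all $q<\infty$, and $d(u-f)\in L^{3/2}(Y)$.

\begin{proposition}\label{energy}
Let $f$ be a smooth conformal factor, and let $G=e^{u-f}/(1+e^{u-f})$. Then
\[
\int_Y|\p G|^2\,dV\leq\|f\|.
\]
\end{proposition}

\begin{proof}
Put $v=u-f$. The function $\chi_j(G-\varepsilon)_+$ has compact support in the set where $t$ is a submersion to $\P^1$. Test Lemma \ref{bochner} against it. The term containing $d\chi_j$ tends to zero by H\"older's inequality. Let $j\to\infty$ and then $\varepsilon\to0$. By \eqref{coarea},
\[
\int_Y\Big(G(1-G)\,Q(v,v)+2(1-a)\,G\sum_{k>1}|v_k|^2\Big)dV\leq\|f\|.
\]
The integrand is at least $G(1-G)|\p v|^2$, which is at least $|\p G|^2$.
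\end{proof}

Proposition \ref{energy} gives information only where $u$ is close to $f$. The next result provides finitely many conformal factors that follow every range of values of $u$ carrying a definite part of the fibre.

\begin{proposition}\label{bands}
For each integer $l\geq3$ there are conformal factors $f_{1,l},\dots,f_{l-1,l}$ with $\|f_{k,l}\|\leq8\pi l$ such that the following holds for almost every $t$. If $I$ is an interval with $P_t(u\in I)\geq3/l$, then $f_{k,l}(t)\in I$ for some $k$.
\end{proposition}

\begin{proof}
Let $\Phi$ be a smooth convex function on $\mathbb R$ with $\Phi=0$ near $-\infty$ and $\Phi'=1$ near $+\infty$. For $\xi,\zeta\in\C$, put $\phi=\Phi(u-\mathrm{Re}(\xi t+\zeta))$. Then $\mathcal L\phi\geq0$ by Lemma \ref{bochner}. For $0\leq\eta\in C_c^\infty(\C)$, regarded as a function of $t$,
\[
0\leq\int\chi_j\eta\,\mathcal L\phi\,dV=\int\big(\chi_j\phi\,\mathcal L\eta+\phi\,Q(\eta,\chi_j)-\eta\,Q(\chi_j,\phi)\big)dV.
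\]
The integrals of the last two terms tend to zero, because $\phi\,d\eta$ and $\eta\,d\phi$ lie in $L^{3/2}$. By \eqref{dsh} on $W$, the function $u$ is integrable for $P_t\wedge d\ell$ over compact subsets of $\C$. We conclude that $\int\eta_{t\bar t}\big(\int\phi\,dP_t\big)d\ell\geq0$. Now let $\Phi$ converge uniformly to the positive part. Since $\xi$ and $\zeta$ are arbitrary,
\[
\Psi(t,\zeta)=\int(u-\mathrm{Re}\,\zeta)_+\,dP_t
\]
is plurisubharmonic on $\C^2$ in the sense of distributions. It is convex in $\mathrm{Re}\,\zeta$. So for almost every $t$ it agrees with its plurisubharmonic representative for all $\zeta$.

Let $u_t^*$ be the decreasing rearrangement of $u$ on $(0,1)$ with respect to $P_t$. For $0<x<1$,
\[
U_x(t):=\int_0^xu_t^*=\inf_{b\in\mathbb R}\big(\Psi(t,b)+xb\big).
\]
Kiselman's minimum principle \cite{Kis78} says that the infimum over $\zeta$ of a plurisubharmonic function on $\C^2$ independent of $\mathrm{Im}\,\zeta$ is subharmonic in $t$. So $U_x$ agrees almost everywhere with a subharmonic function. The same argument applies in the coordinate $1/t$. Hence $U_x/x$ is a conformal factor with nonnegative curvature, and its total curvature is $4\pi$.

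Put $U_0=0$ and $f_{k,l}=l(U_{k/l}-U_{(k-1)/l})$. This is a conformal factor with $\|f_{k,l}\|\leq8\pi l$, and it is the mean of $u_t^*$ over $((k-1)/l,k/l)$. If $P_t(u\in I)\geq3/l$, then $\{u_t^*\in I\}$ contains one of these intervals with $k\leq l-1$.
\end{proof}

\section{Volume forms on isotrivial Fano fibrations}\label{volume}

Let $F$ be admissible of dimension $m$. Let $(Y,\omega)$ be bimeromorphic to $X_N$ and satisfy \eqref{mixed}. We apply Section \ref{pencil} to the function $t$, choosing $W$ projective and dominating $X_N$. In this section $N$ is large, and all constants $C$ depend only on $(F,\iota)$.

Fix an $\iota$-invariant orbifold volume form $\nu=e^{-\phi_F}$ on $F$ of mass one whose Ricci form $\omega_F=dd^c\phi_F$ is positive. Condition (2) of Definition \ref{adm} gives $\alpha_0\in(1,2)$ such that
\begin{equation}\label{alpha}
\int_Fe^{-\alpha_0(\varphi-\sup\varphi)}\,d\nu\leq C\quad\text{for every $\omega_F$-plurisubharmonic $\varphi$.}
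\end{equation}
(The analytic and the algebraic $\alpha$-invariants agree; see the appendices of \cite{CS08} and \cite{Ber13}.) In particular, $\sup\varphi-\int\varphi\,d\nu\leq C$. Fix a rational number $\lambda\in(1,\alpha_0)$.

The manifold $Y$ is K\"ahler and Moishezon, hence projective. It is rationally connected, so $H^{2,0}(Y)=0$. Approximate $[\omega]$ by a rational class and apply \cite{Tia90}. We find a multiple $\omega'$ of the Fubini--Study form of a projective embedding of $Y$ such that
\[
\tfrac12\omega\leq\omega'\leq\omega.
\]
The embedding induces a linear system $\mathcal M$ on $F\times C_N$ without fixed components. Since $H^1(F,\mathcal O_F)=0$, its class is $k(-K_F+B)$, where $k>0$ and $B$ is a $\Q$-divisor on $C_N$. We rescale $\omega$ and $\omega'$ so that the pull-back of $\omega'$ is $dd^c\phi$, with
\[
\phi=\frac1k\log\sum_j|s_j|^2
\]
for a basis $s_j$ of $\mathcal M$. Let $L$ be the $\Q$-line bundle on $W$ with the smooth semipositive curvature form $\omega'$.

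Put $\psi=\int_F(\phi-\phi_F)\,d\nu$ and $\tau=\psi+\phi_F-\phi$. The weight $\psi$ is subharmonic. It is locally bounded, because no fibre is a fixed component of $\mathcal M$. The function $\tau$ descends to $X_N$, and by \eqref{alpha}, on every fibre
\begin{equation}\label{tau}
\tau\geq-C,\qquad\int_Fe^{\alpha_0\tau}d\nu\leq C.
\end{equation}

Away from the points $t_i$, the fibration $X_N\to\P^1$ is locally a product. Let $\p_t$ be the corresponding lift of $\p/\p t$. For general $y\in F$, the curve $\{y\}\times C_N$ misses the base locus of $\mathcal M$. So $dd^c\psi$ is absolutely continuous, and it descends to the measure $A\,d\ell$ on $\P^1$, where
\[
A(t)=\int_F|\p_t|^2_{\omega'}\,d\nu.
\]
This measure has locally bounded potentials, and therefore so does every smaller positive measure. Since $dt(\p_t)=1$,
\begin{equation}\label{upper}
\int_Fe^{-u}d\nu\leq\int_F|\p_t|_\omega^2\,d\nu\leq2A(t).
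\end{equation}

Let $Y^\circ\subset Y$ be a small nonempty Zariski open set, identified with an open subset of $X_N$ lying over the smooth locus of $F$ and over $\C\setminus\{t_i\}$. For a volume form $\Omega$, we write $dd^c\log\Omega$ for $dd^c$ of the logarithm of its local density. On $Y^\circ$,
\begin{equation}\label{ric1}
dd^c\log(e^\tau\nu\wedge d\ell)=A\,d\ell-\omega'.
\end{equation}
We measure the degeneration of the volume form of a fibre by
\[
\varrho=\frac{d\nu}{dP_t},\qquad\mathcal E(t)=\int_F\log^+\!\varrho\;d\nu.
\]

We need a second volume form. It comes from the following theorem, which we state only for smooth twisting metrics.

\begin{theorem}[\cite{BEGZ10}, \cite{CGP21}]\label{CGP}
Let $W\to\P^1$ be a morphism with connected fibres from a projective manifold. Let $L'$ be a $\Q$-line bundle on $W$ with a smooth semipositive metric $e^{-\phi'}$. Suppose that $K_{W_t}+L'$ is big for general $t$. Then, for general $t$, there is a unique plurisubharmonic weight $\chi_t$ with minimal singularities on $K_{W_t}+L'$ such that
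\[
\langle(dd^c\chi_t)^m\rangle=e^{\chi_t-\phi'},
\]
where the brackets denote the non-pluripolar product. Over a nonempty Zariski open subset of $\P^1$, these weights form a plurisubharmonic weight on $K_{W/\P^1}+L'$.
\end{theorem}

\begin{lemma}\label{KE}
There are a function $\gamma$ and a closed positive current $\Theta$ on $Y^\circ$ such that
\begin{equation}\label{ric2}
dd^c\log(e^\gamma\nu\wedge d\ell)=\Theta-\lambda\omega',\qquad\mathrm{tr}_\omega\Theta\geq C^{-1}(e^\gamma\varrho)^{1/m}.
\end{equation}
On almost every fibre,
\begin{equation}\label{gamma}
\int_Fe^\gamma d\nu=1,\qquad\gamma\leq\lambda\tau+C,\qquad\int_F|\gamma|\,d\nu\leq C.
\end{equation}
\end{lemma}

\begin{proof}
For general $t$, the restriction of $\mathcal M$ to $F$ has no fixed components. By condition (1) of Definition \ref{adm}, $K_{W_t}+L$ is $\Q$-linearly equivalent to an effective divisor. Hence $K_{W_t}+\lambda L$ is big, with volume at least $(\lambda-1)^m(L|_{W_t})^m$.

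Apply Theorem \ref{CGP} with $L'=\lambda L$, and let $\Theta$ be the curvature of the resulting weight. The mass of $\langle(dd^c\chi_t)^m\rangle$ takes a fixed value $v_1\geq C^{-1}v_0$ for very general $t$. Define $\gamma$ by $\langle(dd^c\chi_t)^m\rangle=v_1e^\gamma\nu$. This gives the first identity in each of \eqref{ric2} and \eqref{gamma}. The mixed Monge--Amp\`ere inequality \cite[Proposition~1.11]{BEGZ10} gives
\[
dd^c\chi_t\wedge\omega^{m-1}\geq(v_1e^\gamma\varrho/v_0)^{1/m}\omega^m
\]
on the fibres. Integrate this over $t$. Since the trace of $\Theta$ dominates its trace along the fibres, we get the inequality in \eqref{ric2}.

The map $W_t\to F$ is an isomorphism outside a subset of codimension two in $F$. So $\gamma-\lambda\tau$ is $(\lambda-1)\omega_F$-plurisubharmonic on $F$. Write it as $c+\varphi$ with $\sup\varphi=0$. By \eqref{tau} and Jensen's inequality, $\int e^{\lambda\tau+\varphi}d\nu$ lies between $C^{-1}$ and $C$. Thus $|c|\leq C$, and \eqref{gamma} follows.
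\end{proof}

The next lemma is where the double fibres enter. It holds whether or not they are contracted on $Y$.

\begin{lemma}\label{poles}
There is $\kappa=\kappa(F,\iota)\in(0,\frac18]$ with the following property. Let $\Omega$ be $e^\tau\nu\wedge d\ell$ or $e^\gamma\nu\wedge d\ell$, and let $E\subset Y$ be a prime divisor. Then $\Omega/dV$ is bounded near a general point of $E$; here we use the coordinate $1/t$ if $t(E)=\infty$. If $t(E)=t_i$, then $|t-t_i|^{-4\kappa}\,\Omega/dV$ is bounded there as well.
\end{lemma}

\begin{proof}
Suppose first that $E$ dominates $\P^1$. Then the order of $e^\tau\nu\wedge d\ell$ along $E$ is a discrepancy of the canonical pair $(F,\frac1k\mathcal M|_F)$, or zero. So it is nonnegative. The form $e^\gamma\nu\wedge d\ell$ is bounded because a plurisubharmonic weight is locally bounded above.

Suppose now that $t(E)=t_0$ is a point, and put $d=\ord_E(t-t_0)$. Both forms are at most $Ce^{\lambda\tau}\nu\wedge d\ell$. Near a general point of $E=\{z_1=0\}$, the density of this last form is comparable to $|z_1|^{2o}$ for some real number $o$.

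Let $\sigma\neq0$ be an $\iota$-invariant section of a multiple of $-K_F$ that vanishes on the fixed locus of $\iota$. By \eqref{tau} and H\"older's inequality, there is $\kappa_1\in(0,\frac12]$ with $\int_F|\sigma|^{-2\kappa_1}e^{\lambda\tau}d\nu\leq C$ on every fibre. Hence
\[
|t-t_0|^{-2\beta}|\sigma|^{-2\kappa_1}e^{\lambda\tau}\nu\wedge d\ell
\]
is integrable over a neighbourhood of $t_0$ for every $\beta<1$. It follows that
\[
o\geq d-1+\kappa_1\ord_E\sigma.
\]
In particular $o\geq0$, and $o\geq d/2$ if $d\geq2$.

It remains to treat $t_0=t_i$ and $d=1$. In this case the quadratic extension $\C(F\times C_N)/\C(Y)$ is ramified along $E$. So the involution acts trivially on the residue field of the valuation lying over $\ord_E$, and it fixes the centre of that valuation pointwise. Therefore $\ord_E\sigma\geq\frac12$ and $o\geq\kappa_1/2$. Take $\kappa=\kappa_1/4$.
\end{proof}

Define a measure on $\P^1$ by
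\begin{equation}\label{m}
\fm=\frac{A\,d\ell}{4\pi}+\kappa\sum_{i=1}^N\delta_{t_i}.
\end{equation}
In the rest of the paper, $z$ is an affine coordinate on the $t$-line. Once it is chosen, $u$, $d\ell$, $A$ and all conformal factors are computed with respect to $z$. The measure $\fm$ does not depend on this choice.

\begin{proposition}\label{weighted}
Fix $i$. Let $\fn$ and $\fp=p\,d\ell$ be positive measures supported in $\{|t-t_i|\leq\frac14\}$, with $p$ bounded. Assume that
\[
\fn\leq\fm+\kappa\delta_{t_i},\qquad1+\fp(\C)<\fn(\C)\leq4.
\]
Let $w$ be a positive constant times $\exp\int\log|z-z'|^2\,d(\fp-\fn)(z')$. Then there is a function $h$ with
\[
|h-\tau-\log\varrho-u-\log w|\leq C\quad\text{over }D=\{|t-t_i|\leq\tfrac12\}
\]
such that
\begin{equation}\label{key}
\int_D\Big(\mathcal E+\int_F\big(|\p h|_\omega^2+p\,e^u\big)d\nu\Big)w\,d\ell\leq C\int_\C w\,d\ell.
\end{equation}
Locally on $Y^\circ$, $h$ is the sum of a smooth function and a subharmonic function of $z$.
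\end{proposition}

\begin{proof}
Choose $\lceil1/\kappa\rceil$ of the points $t_j$, at distance at least $1$ from $t_i$ and at least $C^{-1}$ from one another. Let $w_0$ be the product of $|t-t_j|^{-2\kappa}$ over these points. Then $C^{-1}\leq w_0\leq C$ on $D$, and $ww_0=O(|t|^{-4})$ at infinity. Outside $D$, the function $w$ is comparable to a constant times $|t-t_i|^{-2(\fn(\C)-\fp(\C))}$. Hence $\int ww_0\,d\ell\leq C\int w\,d\ell$.

Define $h$ and $h'$ by
\[
e^hdV=ww_0\,e^\tau\nu\wedge d\ell,\qquad e^{h'}dV=ww_0\,e^{(\tau+\gamma)/2}\nu\wedge d\ell.
\]
By \eqref{coarea}, $h=\tau+\log\varrho+u+\log(ww_0)$. Away from the points $t_j$ we have $dd^c\log(ww_0)\geq2\pi\fp-\frac12A\,d\ell$. So \eqref{ric1} and \eqref{ric2} give, on $Y^\circ$,
\[
dd^ch\geq2\pi\fp-\omega+\Ric(\omega),\qquad dd^ch'\geq\tfrac12\Theta-2\omega+\Ric(\omega).
\]
Near $t_j$ we have $ww_0=O(|t-t_j|^{-4\kappa})$, and $ww_0$ is locally bounded elsewhere on $\C$. By Lemma \ref{poles}, $h$ and $h'$ are bounded above near the general point of every divisor of $Y$. They therefore extend to quasi-plurisubharmonic functions on $Y$.

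If $v$ is quasi-plurisubharmonic, then $e^v$ is bounded and $\Delta e^v\geq e^v((\Delta v)_{\rm ac}+|\p v|^2)$ as measures. Integrate this over $Y$ for $v=h$ and $v=h'$. Since the scalar curvature is nonnegative,
\[
\int_Ye^h(|\p h|^2+pe^u)\,dV\leq C\int_Ye^hdV,\qquad
\int_Ye^{h'}(e^\gamma\varrho)^{1/m}dV\leq C\int_Ye^{h'}dV.
\]
Both right-hand sides are at most $C\int w\,d\ell$, by \eqref{tau} and \eqref{gamma}. Finally, $\tau\geq-C$ and
\[
\log^+\!\varrho\leq m\,e^{(\tau+\gamma)/2}(e^\gamma\varrho)^{1/m}+C(1+|\gamma|).
\]
Together with \eqref{gamma}, this proves \eqref{key}.
\end{proof}

The following lemma links Propositions \ref{bands} and \ref{weighted}.

\begin{lemma}\label{level}
For every $K\geq1$ there is $l=l(K)$ such that the following holds for almost every $z$ and every $b\in\mathbb R$. If
\[
\mathcal E(z)\leq K,\qquad\int_Fe^ud\nu\leq Ke^b,\qquad2A(z)\leq Ke^{-b},
\]
then $|f_{k,l}(z)-b|\leq\log4K$ for some $k$.
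\end{lemma}

\begin{proof}
By \eqref{upper} and Chebyshev's inequality, the set where $|u-b|\leq\log4K$ and $\varrho\leq e^{4K}$ has $\nu$-measure at least $\frac14$. So its measure for $P_t$ is at least $\frac14e^{-4K}$. Apply Proposition \ref{bands} with $l\geq12e^{4K}$.
\end{proof}

\section{Double fibres and nonexistence of K\"ahler models}\label{proof}

In this section we prove Theorem \ref{general}. Suppose that it fails. Then there is a model $(Y,\omega)$ of $X_N$ satisfying \eqref{mixed} for each $N$ in a sequence tending to infinity. We suppress the index $N$, and we pass to subsequences freely.

We first select a double fibre near which there is little energy. Let $\rho_i>0$ be the largest radius such that $\fm(|t-t_i|<\rho_i)\leq3$. The closed disc of this radius has mass at least $3$. Because of the atoms in \eqref{m}, $\rho_i\leq C/N$.

By convolution with rotations of the sphere, choose smooth conformal factors $\hat f_{k,l}$ such that $\|\hat f_{k,l}\|\leq8\pi l$ and the spherical $L^1$ norm of $\hat f_{k,l}-f_{k,l}$ is at most $N^{-1}\min_i\rho_i^2$. Let $G_{k,l}$ be the function attached to $\hat f_{k,l}$ in Proposition \ref{energy}. The measure
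\[
\sum_{l\geq3}2^{-l}\sum_k\Big(|dd^cf_{k,l}|+t_*\big(|\p G_{k,l}|^2dV\big)\Big)
\]
on $\P^1$ has mass bounded independently of $N$. At least $C^{-1}\sqrt N$ of the discs $D_i=\{|t-t_i|<N^{-1/2}\}$ are pairwise disjoint. So we can choose $i=i(N)$ such that, for all fixed $k$ and $l$,
\begin{equation}\label{small}
|dd^cf_{k,l}|(D_i)\to0,\qquad\int_{t^{-1}(D_i)}|\p G_{k,l}|^2dV\to0.
\end{equation}
Put $z=(t-t_i)/(\rho_it_i)$ and $\D=\{|z|<1\}$.

\begin{lemma}\label{slow}
Fix $k$ and $l$, and let $f=f_{k,l}$.
\begin{enumerate}
\item There are constants $c_N$ such that $f-c_N$ and $\hat f_{k,l}-c_N$ tend to $0$ in $L^1(\D)$.
\item Let $\mathcal A$ be a sequence of round annuli in $\{|t-t_i|\leq C/N\}$, with ratio of radii $e^{\Lambda}$, $\Lambda=\Lambda_N\geq1$. Then there are constants $c_N'$ such that the mean of $|f-c'_N|$ for the cylindrical measure of $\mathcal A$ is $o(\Lambda)$.
\end{enumerate}
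\end{lemma}

\begin{proof}
Up to a constant,
\[
f(t)=\frac1{2\pi}\int_{\P^1}\log\frac{|t-t'|^2}{1+|t'|^2}\,dd^cf(t').
\]
The contribution of $\P^1\setminus D_i$ has gradient $O(\sqrt N)$ on $\{|t-t_i|\leq C/N\}$, so its oscillation there tends to zero. Uniformly in $t'$, the mean oscillation of $\log|t-t'|$ is $O(1)$ on a disc and $O(\Lambda)$ on $\mathcal A$. Now use \eqref{small} and the choice of $\hat f_{k,l}$.
\end{proof}

The next lemma says that the base has no long thin neck near the chosen fibre.

\begin{lemma}\label{neck}
There are no $z_0\in\overline\D$ and $r=r_N\to0$ such that, along a subsequence,
\[
\fm(|z-z_0|<r)\geq1\quad\text{and}\quad\fm(r\leq|z-z_0|\leq1)\to0.
\]
\end{lemma}

\begin{proof}
Suppose there are. In this proof we translate $z$ so that $z_0=0$, and we put $s=\log|z|^2$ and $\theta=\arg z$. Then $d\ell=|z|^2ds\,d\theta$. Fix a small $\delta\in(0,\kappa/2)$. The constants $C$ below do not depend on $\delta$, provided that $N$ is large in terms of $\delta$.

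Define $\fn=\fn_1+\fn_2\leq\fm$ as follows. Let $\fn_1$ be a part of $\fm|_{\{|z|<r\}}$ of mass $1-\delta$. Let $\fn_2$ be $\fm|_{\{r\leq|z|<r'\}}$ plus a part of $\fm|_{\{|z|=r'\}}$, with $r'$ chosen so that $\fn_2$ has mass $2\delta$. Then $r'>1$. By \eqref{m}, the support of $\fn$ lies in $\{|t-t_i|\leq C/N\}$.

Consider the concave function
\[
y(s)=s-\int\max(s,\log|z'|^2)\,d\fn(z')+c,
\]
where $c$ is chosen so that $\max y=0$. It has the following properties.
\begin{itemize}
\item $|y'|\leq\delta$ for $s>\log r^2$.
\item $y'\geq\delta/2$ on $(\log r^2,0)$. In particular $y(\log r^2)\to-\infty$.
\item $y'=-\delta$ for $s>\log r'^2$.
\end{itemize}
Let $s_0$ be a maximum point of $y$, and let $\Lambda$ be the length of the interval $I=\{y\geq-1\}$. This interval extends at least $1/\delta$ on each side of $s_0$, and at most $1/\delta$ beyond $\log r'^2\geq s_0$. So $\Lambda\geq2/\delta$, and $I\cap\{s<\log r'^2\}$ has length at least $\Lambda/2$. Let $I'$ be the middle third of this last interval, and put $\mathcal A=\{s\in I'\}$. By concavity, $|y'|\leq6/\Lambda$ on $I'$. On $\mathcal A$ we have $\fm=\fn$, and the mass of $\fn$ is the decrease of $y'$. Hence
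\begin{equation}\label{thin}
\fm(\mathcal A)\leq12/\Lambda.
\end{equation}
Concavity also gives $y(s)\leq-|s-s_0|/\Lambda$ outside $I$.

Let $\fp=p\,d\ell$ be the multiple of $ds\,d\theta$ on $\mathcal A$ of mass $1/(2\Lambda)$. Then $p\geq C^{-1}\Lambda^{-2}|z|^{-2}$ on $\mathcal A$, and $\fn(\C)-\fp(\C)>1$. Up to a constant, the potential of $\fp$ is a function $q(s)$ with $0\leq q\leq(s-\inf I)_+/(2\Lambda)$. We normalize the weight of Proposition \ref{weighted} by
\[
|z|^2w=e^{y+q}\exp\Big(-\int\log\frac{|z-z'|^2}{\max(|z|,|z'|)^2}\,d\fn(z')\Big).
\]
The last factor is at least $C^{-1}$. Its mean over a circle $|z|=\mathrm{const}\geq2r$ is at most $C$. Indeed, the contribution of $\fn_1$ is bounded there, and for $\fn_2$, which has mass at most $\frac18$, we use Jensen's inequality.

The disc $|z|\leq4r$ has $\fn$-mass at most $1-\delta/2$. So Jensen's inequality also gives
\[
\int_{|z|\leq2r}w\,d\ell\leq C_\delta\,e^{y(\log r^2)}\to0.
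\]
Consequently $\int w\,d\ell\leq C\Lambda$, while $|z|^2w\geq C^{-1}$ on $\mathcal A$.

By \eqref{key} and \eqref{thin}, the cylindrical means over $\mathcal A$ of
\[
\mathcal E,\qquad\Lambda^{-2}|z|^{-2}\int_Fe^ud\nu,\qquad\Lambda^2|z|^2A
\]
are all at most $C$. So Lemma \ref{level} applies on half of $\mathcal A$, with $b=s+\log\Lambda^2$ and with $K$ and $l$ independent of $\delta$. Along a subsequence there is a fixed $k$ such that
\[
|f_{k,l}-s-\log\Lambda^2|\leq C
\]
on a proportion at least $1/(2l)$ of $\mathcal A$. By Lemma \ref{slow}(2), $f_{k,l}$ is within $o(\Lambda)$ of a constant outside a proportion $o(1)$ of $\mathcal A$. But $s$ is uniformly distributed on an interval of length at least $\Lambda/6$. Therefore
\[
\frac1{2l}\leq\frac C\Lambda+o(1)\leq C\delta+o(1).
\]
This is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
From now on, constants may depend on the chosen subsequence, but not on $N$.

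\smallskip\noindent\emph{Step 1. Choice of a weight.}
Take measures $\fn\leq\fm$ of mass $3$ on $\overline\D$ that converge weakly. Suppose that the limit is supported at a single point $z_0$. By Lemma \ref{neck} and a diagonal argument, there is $r_0>0$ such that $\fm(r_0\leq|z-z_0|\leq1)$ stays bounded away from zero along a subsequence. We then replace $\fn$ by its average with a part of $\fm$ of fixed small mass on this annulus. So in all cases we may assume that the limit has mass greater than $1$ and is not supported at a point.

Multiply $\fn$ by a suitable constant less than $1$. We obtain measures $\fn\leq\fm$, supported in $|z|\leq2$ and of fixed mass in $(1,2)$, whose limit has all its atoms smaller than $1-\kappa'$ for some $\kappa'\in(0,\kappa]$. Put
\[
w=\exp\Big(-\int\log|z-z'|^2d\fn(z')\Big).
\]
Then $w\geq C^{-1}$ on $\D$, and
\begin{equation}\label{BM}
\int_\C w\,(1+|z|^{-2\kappa'})\,d\ell\leq C.
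\end{equation}
Indeed, the tail is controlled because $\fn(\C)>1$. On small discs of a fixed radius, the mass of $\fn+\kappa'\delta_0$ is at most a fixed number less than $1$, and Jensen's inequality applies.

\smallskip\noindent\emph{Step 2. Estimates over the unit disc.}
Write $d\mu=\nu\wedge d\ell$. Apply Proposition \ref{weighted} to $\fn$ and $\fp=0$, and let $h$ be the resulting function. Using also \eqref{upper} and $\fm(\D)\leq3$, we get
\begin{equation}\label{bounds}
\int_\D(\mathcal E+A)\,d\ell+\int_{z^{-1}(\D)}\big(|\p h|^2_\omega+|\p_z|_\omega^2+e^{-u}\big)d\mu\leq C.
\end{equation}

Next let $0<r\leq1$. Apply Proposition \ref{weighted} to $\fn+\kappa'\delta_0$ and to the uniform measure $\fp$ of mass $\kappa'/2$ on $\{|z|<r\}$. The corresponding weight is comparable to $w\,|z|^{-2\kappa'}\max(|z|,r)^{\kappa'}$. Its integral is at most $C$ by \eqref{BM}, and it is at least $C^{-1}r^{-\kappa'}$ on $\{|z|<r\}$. Hence
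\begin{equation}\label{decay}
\frac1{r^2}\int_{|z|<r}e^u\,d\mu\leq Cr^{\kappa'},
\end{equation}
with $C$ independent of $r$. By \eqref{coarea}, \eqref{tau} and \eqref{BM}--\eqref{decay}, we also have
\begin{equation}\label{hplus}
\int_{z^{-1}(\D)}h_+\,d\mu\leq C,\qquad d\mu\leq Ce^h\,dV\ \text{ over }\D.
\end{equation}

By \eqref{bounds} and \eqref{decay} with $r=1$, Lemma \ref{level} applies with $b=0$ on half of $\D$. So there are fixed $k$ and $l$ such that $f_{k,l}$ is bounded on a subset of $\D$ of definite measure. By Lemma \ref{slow}(1), after passing to a subsequence, $\hat f_{k,l}$ converges in $L^1(\D)$ to a finite constant. Put $G=G_{k,l}$.

\smallskip\noindent\emph{Step 3. The function $G$ becomes independent of $z$.}
The sector $\Sigma=\{0<|z|<1,\ |\arg z|<\pi/4\}$ lies in $\{|t|>1\}$. So the part of $X_N$ over it is $F\times\Sigma$. Let $\eta$ be the continuous piecewise linear function of $h$ that equals $1$ for $h\leq K$ and $0$ for $h\geq2K$. Then
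\[
|\p_z(\eta G)|\leq|\p_z|_\omega\big(\eta\,|\p G|_\omega+K^{-1}|\p h|_\omega\big).
\]
By \eqref{hplus} and \eqref{small},
\[
\int_{F\times\Sigma}\eta^2|\p G|^2d\mu\leq Ce^{2K}\int_{t^{-1}(D_i)}|\p G|^2dV\to0.
\]
The Cauchy--Schwarz inequality and \eqref{bounds} now give
\[
\int_{F\times\Sigma}|\p_z(\eta G)|\,d\mu\leq C/K+o(1).
\]

For general $y\in F$, all but finitely many points of $\{y\}\times\Sigma$ lie in $Y^\circ$. On their complement $\eta G$ is bounded and belongs to $W^{1,1}_{\rm loc}$. So $\eta G(y,\cdot)\in W^{1,1}(\Sigma)$ for almost every $y$, and we may apply the $L^1$ Poincar\'e inequality of $\Sigma$. Moreover $\int_{F\times\Sigma}(1-\eta)\,d\mu\leq C/K$ by \eqref{hplus}. Let $\bar G(y)$ be the mean of $G(y,\cdot)$ over $\Sigma$. Letting $N\to\infty$ and then $K\to\infty$, we conclude that
\begin{equation}\label{const}
\int_{F\times\Sigma}|G-\bar G|\,d\mu\to0.
\end{equation}

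\smallskip\noindent\emph{Step 4. The contradiction.}
The integral of $e^{-u}$ is bounded by \eqref{bounds}, and $\hat f_{k,l}$ converges to a constant. So $u-\hat f_{k,l}\geq-C$ on half of $F\times\Sigma$. Thus the mean of $G$ over $F\times\Sigma$ is at least some $c_0>0$. By \eqref{const}, for each fixed $r$ the mean of $G$ over $F\times(\Sigma\cap\{|z|<r\})$ is at least $c_0-o(1)$.

On the other hand, $G\leq\min(1,e^{u-\hat f_{k,l}})$. So by \eqref{decay} the same mean is at most $Cr^{\kappa'}+o(1)$, with $C$ independent of $r$. For small $r$ this is a contradiction.
\end{proof}

\section{An admissible Fano threefold with an involution}\label{example}

In this section we check that the threefold $F$ of \eqref{F} is admissible, and we prove Theorem \ref{main}. Denote its two equations by $f$ and $g$. For $j=2,3$, let $S_j=F\cap\{x_j=0\}$. Multiplicities are always taken in local uniformizing charts, or equivalently on the affine cone.

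\begin{lemma}\label{qs}
The affine cones over $F$ and $S_3$ are smooth outside the origin. The surface $S_2$ has multiplicity at most $2$ at every point.
\end{lemma}

\begin{proof}
The hypersurface $f=0$ and its sections by $x_2=0$ and by $x_3=0$ are smooth outside the origin. By Bertini's theorem, we need only consider the points where all five monomials of $g$ vanish. These satisfy $x_2=x_7=x_3x_4=x_4x_5=0$, and there
\[
df=4x_3^3\,dx_3+3x_4^2\,dx_4+2x_6\,dx_6+x_5\,dx_7,\qquad dg=c_2x_6^2\,dx_2+c_4x_5^2\,dx_4.
\]
If $x_5\neq0$, these forms are independent modulo $dx_2$ and $dx_3$. If $x_5=0$, then $x_6\neq0$, and they are independent modulo $dx_3$. In the second case, the equation $f=0$ eliminates $x_6$, and $g$ contains $x_7^2$. So $S_2$ has multiplicity at most $2$.
\end{proof}

The cone over $F$ is a four-dimensional complete intersection with an isolated singularity, so it is factorial. Hence $\mathrm{Cl}(F)$ is generated by $\mathcal O(1)=-K_F$, and $(-K_F)^3=1/30$. There is no divisor of degree $1$, and $S_2$ is the only one of degree $2$. It follows that $S_2$, $S_3$ and every $S_4=\{x_4=cx_2^2\}$ are prime divisors. The cone over $F$ is finite of degree $4$ over the space with coordinates $x_2,\dots,x_5$. So $S_4$ has multiplicity at most $4$ everywhere.

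The singular points of $F$ are as follows.
\begin{itemize}
\item Finitely many points of type $\frac12(1,1,1)$, where $x_3=x_5=x_7=0$.
\item Finitely many points of type $\frac13(1,1,2)$, where $x_2=x_4=x_5=x_7=0$.
\item One point of type $\frac15(1,2,3)$, where only $x_5$ is nonzero. Its local coordinates are $x_6,x_2,x_3$, and $x_4$ vanishes there to order at least $2$.
\end{itemize}
All of them are terminal. The last one is the only point of $F$ with $x_2=x_3=x_4=0$.

\begin{lemma}\label{multone}
Every effective $\Q$-divisor $D\sim_\Q-K_F$ has multiplicity at most $1$ at every point.
\end{lemma}

\begin{proof}
By convexity we may assume that $D$ has irreducible support. Let $x\in F$ be a point of index $r$. The table gives a prime divisor $S$ through $x$ and two forms that vanish at $x$. Each letter $c$ stands for a suitable constant.
\[
\begin{array}{l|c|c|l|c}
\text{position of }x&r&S&\text{forms}&\beta\\\hline
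x_2x_3\neq0&1&S_4&x_3^2-cx_2^3,\ \ x_5-cx_2x_3&6\\
x_2\neq0=x_3&1&S_3&x_4-cx_2^2,\ \ x_5^2-cx_2^5&10\\
x_2\neq0=x_3&2&S_3&x_4-cx_2^2,\ \ x_5&10\\
x_2=0\neq x_3&1&S_2&x_4^3-cx_3^4,\ \ x_5^3-cx_3^5&15\\
x_2=0\neq x_3&3&S_2&x_4,\ \ x_5&15\\
x_2=x_3=0\neq x_4&1&S_2&x_3,\ \ x_6^2-cx_4^3&12\\
x_2=x_3=0\neq x_4&2&S_2&x_3,\ \ x_5&10\\
x_2=x_3=x_4=0&5&S_2&x_3,\ \ x_4&15
\end{array}
\]
In each row the two forms have finitely many common zeros on $S$. In the sixth row this holds because the irreducible polynomial $c_4x_4x_5^2+c_5x_7^2$ does not divide $(1+c)x_4^3+x_5x_7$. In the other rows it follows from the finiteness of the projection to $\P(2,3,4,5)$. The number $\beta$ is an upper bound for $r\deg/\mult_x$ of both forms.

Let $\Gamma\subset S$ be an irreducible curve. Intersecting it with one of the two forms that does not vanish on it, we get $\mult_x\Gamma\leq\beta\,(-K_F\cdot\Gamma)$. If $D$ is not supported on $S$, it follows that
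\[
\mult_xD\leq\mult_x(D\cdot S)\leq\frac{\beta\deg S}{30}\leq1.
\]
If $D=S/\deg S$, the claim is the inequality $\mult_xS\leq\deg S$, which was proved above.
\end{proof}

\begin{proposition}\label{Fadm}
The threefold $F$ is admissible.
\end{proposition}

\begin{proof}
On a smooth variety, an effective $\Q$-divisor of multiplicity at most $1$ everywhere gives a canonical pair. An effective $D\sim_\Q-K_F$ has coefficients at most $\frac12$, since there is no divisor of degree $1$. So by Lemma \ref{multone}, $(F,D)$ is klt in each uniformizing chart, and hence it is klt. Birkar \cite{Bir21} proved that if a klt Fano variety has $\alpha\leq1$, then $\alpha$ is the log canonical threshold of some effective $D\sim_\Q-K$. Therefore $\alpha(F)>1$.

Let $\mathcal M\sim_\Q-kK_F$ have no fixed components. By Lemma \ref{multone}, $(F,\frac1k\mathcal M)$ is canonical on the smooth locus. At a point of type $\frac1r(1,b,r-b)$, let $k\mu$ be the order of $\mathcal M$ in the uniformizing chart for the weights $(1,b,r-b)$. By Kawamata's theorem \cite{Kaw96}, the pair is canonical near this point if $\mu\leq1$. For $r=2$ this inequality is Lemma \ref{multone}.

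For $r=3$, let $T$ be a general combination of the powers of $x_2,x_4,x_5$ of degree $60$. Its weighted order $e$ is at least $12$. For $r=5$, use the powers of $x_2,x_3,x_4$. The weighted order of $x_4$ is congruent to $4$ modulo $5$, so here $e\geq60$. In both cases $e\geq2rb(r-b)$, and $T$ moves in a linear system with finite base locus. Intersecting $T$ with two general members of $\mathcal M$ gives
\[
\frac{60k^2}{30}\geq\frac{k^2\mu^2e}{rb(r-b)}\geq2k^2\mu^2.
\]
Hence $\mu\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The map $x_6\mapsto-x_6$ is a nontrivial involution of $F$. Let $X$ be a projective resolution of $X_N$, with $N$ even and large. It is a rationally connected fourfold. Proposition \ref{Fadm} and Theorem \ref{general} show that it has the required property.
\end{proof}

By Theorem \ref{main} and the case of surfaces, the smallest dimension in which the Question has a negative answer is three or four.

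\begin{problem}
Is every rationally connected threefold birational to a compact K\"ahler manifold with positive holomorphic sectional curvature? In particular, does Theorem \ref{general} hold for a general del Pezzo surface of degree one with its Bertini involution?
\end{problem}

\begin{thebibliography}{BEGZ10}

\bibitem[Ber13]{Ber13} Berman, R. J. A thermodynamical formalism for Monge--Amp\`ere equations, Moser--Trudinger inequalities and K\"ahler--Einstein metrics. \emph{Adv. Math.} \textbf{248} (2013), 1254--1297.

\bibitem[Bir21]{Bir21} Birkar, C. Singularities of linear systems and boundedness of Fano varieties. \emph{Ann. of Math.} \textbf{193} (2021), 347--405.

\bibitem[BEGZ10]{BEGZ10} Boucksom, S.; Eyssidieux, P.; Guedj, V.; Zeriahi, A. Monge--Amp\`ere equations in big cohomology classes. \emph{Acta Math.} \textbf{205} (2010), 199--262.

\bibitem[CGP21]{CGP21} Cao, J.; Guenancia, H.; P\u aun, M. Variation of singular K\"ahler--Einstein metrics: positive Kodaira dimension. \emph{J. Reine Angew. Math.} \textbf{779} (2021), 1--36.

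\bibitem[CS08]{CS08} Cheltsov, I.; Shramov, C. Log canonical thresholds of smooth Fano threefolds, with an appendix by J.-P. Demailly. \emph{Russian Math. Surveys} \textbf{63} (2008), 859--958.

\bibitem[CLT22]{CLT22} Chu, J.; Lee, M.-C.; Tam, L.-F. K\"ahler manifolds and mixed curvature. \emph{Trans. Amer. Math. Soc.} \textbf{375} (2022), 7925--7944.

\bibitem[CPR00]{CPR00} Corti, A.; Pukhlikov, A.; Reid, M. Fano 3-fold hypersurfaces. In \emph{Explicit birational geometry of 3-folds}, Cambridge Univ. Press, 2000, 175--258.

\bibitem[GHS03]{GHS03} Graber, T.; Harris, J.; Starr, J. Families of rationally connected varieties. \emph{J. Amer. Math. Soc.} \textbf{16} (2003), 57--67.

\bibitem[HW20]{HW20} Heier, G.; Wong, B. On projective K\"ahler manifolds of partially positive curvature and rational connectedness. \emph{Doc. Math.} \textbf{25} (2020), 219--238.

\bibitem[Hit75]{Hit75} Hitchin, N. On the curvature of rational surfaces. \emph{Proc. Sympos. Pure Math.} \textbf{27}, Part 2 (1975), 65--80.

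\bibitem[Kaw96]{Kaw96} Kawamata, Y. Divisorial contractions to 3-dimensional terminal quotient singularities. In \emph{Higher-dimensional complex varieties (Trento, 1994)}, de Gruyter, 1996, 241--246.

\bibitem[KOW18]{KOW18} Kim, I.-K.; Okada, T.; Won, J. Alpha invariants of birationally rigid Fano three-folds. \emph{Int. Math. Res. Not.} (2018). arXiv:1604.00252.

\bibitem[Kis78]{Kis78} Kiselman, C. O. The partial Legendre transformation for plurisubharmonic functions. \emph{Invent. Math.} \textbf{49} (1978), 137--148.

\bibitem[LZZ25]{LZZ25} Li, C.; Zhang, C.; Zhang, X. Mean curvature positivity and rational connectedness. \emph{Calc. Var. Partial Differential Equations} (2025).

\bibitem[Mat22]{Mat22} Matsumura, S. On projective manifolds with semi-positive holomorphic sectional curvature. \emph{Amer. J. Math.} \textbf{144} (2022), 747--777.

\bibitem[Ni21]{Ni21} Ni, L. The fundamental group, rational connectedness and the positivity of K\"ahler manifolds. \emph{J. Reine Angew. Math.} \textbf{774} (2021), 267--299.

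\bibitem[Oka14]{Oka14} Okada, T. Birational Mori fiber structures of $\Q$-Fano 3-fold weighted complete intersections. \emph{Proc. London Math. Soc.} \textbf{109} (2014), 1549--1600.

\bibitem[QSZ26]{QSZ26} Qing, C.; Sun, H.; Zhou, X. Uniform RC-positivity of tangent bundles. arXiv:2609.27556.

\bibitem[SW26]{SW26} Sha, Z.; Wang, J. Uniruledness and the sign of total scalar curvature. arXiv:2609.26640.

\bibitem[Tia90]{Tia90} Tian, G. On a set of polarized K\"ahler metrics on algebraic manifolds. \emph{J. Differential Geom.} \textbf{32} (1990), 99--130.

\bibitem[Yang18]{Yang18} Yang, X. RC-positivity, rational connectedness and Yau's conjecture. \emph{Camb. J. Math.} \textbf{6} (2018), 183--212.

\bibitem[Yang20]{Yang20} Yang, X. RC-positive metrics on rationally connected manifolds. \emph{Forum Math. Sigma} \textbf{8} (2020), e53.

\bibitem[Yau78]{Yau78} Yau, S.-T. A general Schwarz lemma for K\"ahler manifolds. \emph{Amer. J. Math.} \textbf{100} (1978), 197--203.

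\bibitem[Yau82]{Yau82} Yau, S.-T. Problem section. In \emph{Seminar on Differential Geometry}, Ann. of Math. Stud. \textbf{102}, 1982, 669--706.

\bibitem[Yau93]{Yau93} Yau, S.-T. Open problems in geometry. \emph{Proc. Sympos. Pure Math.} \textbf{54}, Part 1 (1993), 1--28.

\bibitem[Zha06]{Zha06} Zhang, Q. Rational connectedness of log $\Q$-Fano varieties. \emph{J. Reine Angew. Math.} \textbf{590} (2006), 131--142.

\bibitem[Zha26]{Zha26} Zhang, S. Positive holomorphic sectional curvature on rational surfaces. arXiv:2606.23333.

\bibitem[ZZ23]{ZZ23} Zhang, S.; Zhang, X. On the structure of compact K\"ahler manifolds with nonnegative holomorphic sectional curvature. arXiv:2311.18779.

\end{thebibliography}
\end{document}
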